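\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\dep}{\operatorname{dep}}
\begin{document}

\begin{center}
{\LARGE\bf Measurable conjugations of multicritical\\[4pt] circle maps are continuous}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $f_i$, $i=1,2$, be $C^3$ circle homeomorphisms with finitely many non-flat critical points and arbitrary irrational rotation numbers $\rho_i$. Suppose that $\psi\circ f_1=f_2\circ\psi$ for a measurable bijection $\psi$ which preserves the class of Lebesgue null sets. Then $\rho_2=\pm\rho_1 \pmod 1$, $\psi$ agrees almost everywhere with a homeomorphism, and the products of the critical orders of $f_1$ and $f_2$ are equal. If each map has one critical point, then $\psi$ is, up to an iterate of $f_2$, the conjugation matching the critical points. In particular, $C^4$ maps with one critical point of odd order are measurably isomorphic if and only if they are $C^1$ conjugate.
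\end{abstract}

\section{Introduction}

Let $S^1=\mathbb R/\mathbb Z$, and write $|A|$ for the Lebesgue measure of $A\subset S^1$. A \textbf{multicritical circle map} is an orientation preserving $C^3$ homeomorphism $f$ of $S^1$ with a finite, non-empty set of critical points, near each of which
$$f(x)=f(c)+\phi(x)|\phi(x)|^{d-1}.$$
Here $\phi$ is a local $C^3$ diffeomorphism with $\phi(c)=0$, and the real number $d=d(c)>1$ is the \textbf{order} of the critical point $c$. The product $\mathcal D(f)=\prod_c d(c)$ is the \textbf{total order} of $f$. All rotation numbers $\rho$ in this paper are irrational. By Yoccoz's theorem \cite{Yo} there is a homeomorphism $\varphi$ with $\varphi\circ f=\varphi+\rho$, and so $f$ has a unique invariant probability measure $\mu$.

With respect to $\mu$ the map $f$ is just a rotation. With respect to Lebesgue measure it is a very different system, as was shown by Khanin \cite{Kh} (see also Graczyk and \'Swi\c atek \cite{GS}) and by de Faria and Guarino \cite{dFG1}.

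\begin{theo}\label{sing}
The measure $\mu$ is singular. Moreover, $f$ has no non-zero $\sigma$-finite invariant measure that is absolutely continuous with respect to Lebesgue measure.
\end{theo}

Consider next two maps with the same rotation number. The topological conjugations between them form a one-parameter family. The following rigidity theorem is due to Khanin and Teplinsky \cite{KT} for analytic maps, and to Guarino, Martens and de Melo \cite{GMM} in the form stated.

\begin{theo}\label{rig}
Let $f_1,f_2$ be $C^4$ maps with the same irrational rotation number, each with one critical point, of the same odd integer order. Then the conjugation matching the critical points is a $C^1$ diffeomorphism.
\end{theo}

De Faria and Guarino \cite{dFG2} studied the quasisymmetry of the other members of the family. For unequal orders Safarov \cite{Sa} obtained

\begin{theo}\label{saf}
Let $f_1,f_2$ have the same irrational rotation number and one critical point each, of different odd orders. Then the conjugation $\psi$ between them is singular, that is, $D\psi=0$ almost everywhere.
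\end{theo}

This parallels a result of Akhadkulov, Dzhalilov and Mayer \cite{ADM} on maps with break points.

\begin{theo}\label{adm}
Let $f_1,f_2$ be piecewise $C^{2+\alpha}$ homeomorphisms with two break points each and the same irrational rotation number, whose invariant measures give equal mass to the arcs between the breaks. If the products of their jump ratios differ, the conjugation is singular.
\end{theo}

The last three theorems start from a conjugation which is already continuous. For systems such as those of Theorem \ref{sing}, ergodic theory uses a much weaker notion.

\begin{defi}{\rm
A \textbf{measurable isomorphism} between $f_1$ and $f_2$ is a bimeasurable bijection $\psi$ between invariant sets of full Lebesgue measure, such that $\psi\circ f_1=f_2\circ\psi$ and both $\psi$ and $\psi^{-1}$ send null sets to null sets.}
\end{defi}

The isomorphism problem asks when such a $\psi$ exists and what it can be. Classical rigidity results of this kind are Ratner's theorem that measurable isomorphisms of horocycle flows are algebraic \cite{Ra}, and the theorem of Shub and Sullivan that absolutely continuous conjugations of expanding circle maps are smooth \cite{SS}. We know of no class of critical circle maps for which the problem has been solved. Our main result needs no arithmetic condition and no relation between the two maps.

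\begin{theo}\label{main}
Let $f_1,f_2$ be multicritical circle maps with irrational rotation numbers $\rho_1,\rho_2$, and let $\psi$ be a measurable isomorphism between them. Then $\rho_2=\pm\rho_1\pmod 1$, and $\psi$ agrees almost everywhere with a homeomorphism conjugating $f_1$ and $f_2$.
\end{theo}

The second result extends Theorem \ref{saf} to any number of critical points and to all real orders. It also covers conjugations between maps of equal order.

\begin{theo}\label{second}
Let $\psi$ be an orientation preserving homeomorphism conjugating two multicritical circle maps $f_1,f_2$. Assume that $\psi$ has a finite positive derivative at one point. Then
\begin{itemize}
\item[(1)] $\mathcal D(f_1)=\mathcal D(f_2)$;
\item[(2)] if $f_2$ has only one critical point, $\psi$ sends every critical point of $f_1$ into the full orbit of that point.
\end{itemize}
Consequently a conjugation violating (1) or (2) is singular.
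\end{theo}

\begin{cor}\label{class}
Measurably isomorphic multicritical circle maps have the same total order. Suppose that each $f_i$ has exactly one critical point $c_i$, of order $d_i$.
\begin{itemize}
\item[(1)] Every measurable isomorphism equals $f_2^s\circ h$ almost everywhere, where $s\in\mathbb Z$ and $h$ is the conjugating homeomorphism with $h(c_1)=c_2$.
\item[(2)] The only measurable isomorphisms of $f_1$ with itself are the iterates of $f_1$.
\item[(3)] If the maps are $C^4$ and the $d_i$ are odd integers, the following are equivalent: $f_1,f_2$ are measurably isomorphic; they are $C^1$ conjugate; $d_1=d_2$ and $\rho_2=\pm\rho_1\pmod 1$.
\end{itemize}
\end{cor}

For several critical points we do not determine all the homeomorphisms that occur in Theorem \ref{main}. The existence statement in (3) comes from Theorem \ref{rig}.

The method goes back to the proof of Theorem \ref{adm}. There the conjugation equation expresses the quotient of the distortions of $f_1^{q_k}$ and $f_2^{q_k}$ through the distortions of $\psi$ at two nearby places. Near a point of positive derivative this quotient must tend to $1$, and one looks for a configuration on which it does not. We prove Theorem \ref{second} in this way. In Theorem \ref{main} the map $\psi$ need not send arcs to arcs, so we replace its derivative by its Jacobian and use Lusin's theorem, in the spirit of \cite{Ra}. The comparison is then made along the four points $x,f^px,f^nx,f^{n+p}x$, with one of $p,n$ built from the return times of $f_1$ and the other from those of $f_2$.

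A soft argument gives $q_k\rho_2\to0\pmod 1$ along the denominators $q_k$ of $\rho_1$. When the partial quotients of $\rho_1$ are unbounded, uncountably many numbers have this property \cite{KL}. Most of the work consists in excluding them.

\section{Preliminaries and Notations}

Let $f$ be a multicritical circle map with rotation number $\rho=[a_1,a_2,\dots]$ and convergents $p_k/q_k$. Put $\theta_k=|q_k\rho-p_k|$, and let $\|\cdot\|$ denote the distance to $\mathbb Z$. Then
$$q_{k+1}=a_{k+1}q_k+q_{k-1},\qquad \theta_{k-1}=a_{k+1}\theta_k+\theta_{k+1},$$
$$\frac1{2q_{k+1}}<\theta_k<\frac1{q_{k+1}},\qquad 2\theta_{k+2}<\theta_k,$$
and
\begin{equation}\label{sep}
\|n\rho\|\ge\theta_{k-1}\quad\text{for }0<|n|<q_k .
\end{equation}

The map $f$ is an isometry of the metric $\delta(x,y)=\|\varphi(x)-\varphi(y)\|$, and $\delta(x,f^nx)=\|n\rho\|$. A \textbf{$\theta_k$-arc} is an arc of $\mu$-measure $\theta_k$; its endpoints have the form $x$, $f^{q_k}x$. Set
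$$B_k(x)=\{y:\delta(x,y)<\theta_k\},\qquad L_k(x)=|B_k(x)|.$$
Thus $f^nB_k(x)=B_k(f^nx)$. If $x_j$ runs through $q_k$ consecutive points of an orbit, the arcs $B_{k-1}(x_j)$ cover the circle with multiplicity at most two, so
\begin{equation}\label{cover}
1\le\sum_jL_{k-1}(x_j)\le2 .
\end{equation}
By the Denjoy--Koksma inequality, the number of these points in an arc $A$ differs from $q_k\mu(A)$ by at most $2$.

The levels $k$ and $m$ are always taken large. We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on the maps, and $X\asymp Y$ if also $Y\lesssim X$. Subscripts indicate further dependence. The integer $N$ is an upper bound for the number of critical points of each map considered.

We use four known results. The first contains the real bounds of Herman and \'Swi\c atek \cite{Sw} and the comparability of symmetric intervals; see \cite{dFdM} and, for multicritical maps, \cite{EdF}.

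\begin{theo}\label{real}
Any two adjacent $\theta_k$-arcs have comparable lengths, uniformly in $k$. For every critical point $c$, the arcs $[c,f^{q_k}c]$ and $[c,f^{q_{k+1}}c]$ have comparable lengths, uniformly in $k$.
\end{theo}

\begin{cor}\label{geo}
There is $\lambda<1$ such that:
\begin{itemize}
\item[(a)] every $\theta_k$-arc containing $x$ has length $\asymp L_k(x)$; if $\delta(x,y)\le M\theta_k$, then $L_k(y)\asymp_ML_k(x)$ and $|x-y|\lesssim_ML_k(x)$;
\item[(b)] $L_{k+l}(x)\lesssim\lambda^lL_k(x)$ for all $x$ and $l\ge0$;
\item[(c)] if $c$ is critical, then $L_{k+1}(c)\asymp L_k(c)$, and $|x-c|\asymp L_k(c)$ whenever $\theta_{k+1}\le\delta(x,c)\le\theta_k$.
\end{itemize}
\end{cor}
\begin{proof}
A $\theta_k$-arc that meets another one is covered by it and its two neighbours, which gives (a). Each half of $B_k(x)$ contains a half of $B_{k+2}(x)$ together with the adjacent $\theta_{k+2}$-arc, which gives (b). Part (c) follows from (a) and the second statement of Theorem \ref{real}.
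\end{proof}

\begin{theo}[Koebe principle; see \cite{dMvS,dFGN}]\label{koebe}
For $\ell,\tau>0$ there is $K=K(\ell,\tau,f)$ with the following property. Let $J\subset T$ be arcs such that $f^n|_T$ is a diffeomorphism, $\sum_{j<n}|f^jT|\le\ell$, and both components of $f^n(T\setminus J)$ have length at least $\tau|f^nJ|$. Then $Df^n(x)\le K\,Df^n(y)$ for all $x,y\in J$.
\end{theo}

\begin{theo}[Yoccoz's lemma; see \cite{dFdM}]\label{yoc}
Let $J_1,\dots,J_{\ell+1}$ be consecutive intervals and $I=J_1\cup\dots\cup J_\ell$. Let $F$ be a $C^3$ diffeomorphism on $I$ with negative Schwarzian derivative and $F(J_\nu)=J_{\nu+1}$. If $|J_1|,|J_\ell|\ge\sigma|I|$, then
$$|J_\nu|\asymp_\sigma |I|/\min(\nu,\ell+1-\nu)^2,\qquad 1\le\nu\le\ell.$$
\end{theo}

\begin{theo}[see \cite{dFGN}]\label{erg}
A multicritical circle map is ergodic with respect to Lebesgue measure.
\end{theo}

\section{The Distortion Tools}

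Define $w_k(x)=(|x-c|/L_k(c))^{d(c)-1}$ if $x\in B_k(c)$ for a critical point $c$, and $w_k(x)=1$ otherwise. Then $w_k\le1$, and near $c$
\begin{equation}\label{w}
w_k(x)\asymp\min\{1,|x-c|/L_k(c)\}^{d(c)-1}.
\end{equation}
Put $W_{k,n}(x)=\prod_{0\le j<n}w_k(f^jx)$. For $n\le q_{k+1}$ at most $2N$ factors differ from $1$, by (\ref{sep}). The first two lemmas put standard consequences of the real bounds in the form we need.

\begin{lemm}\label{master}
For all $x$ and $0\le n\le q_{k+1}$,
$$Df^n(x)\asymp\frac{L_k(f^nx)}{L_k(x)}\,W_{k,n}(x).$$
\end{lemm}
\begin{proof}
Let $J_j=B_k(f^jx)$, and let $T_j$ be the open arc of $\delta$-radius $2\theta_k$ about $f^jx$. By (\ref{sep}) the arcs $T_j$, $j<n$, have multiplicity at most $4$. So their total length is at most $4$, and at most $4N$ of them contain a critical point. On a run of indices $j\le s<j'$ for which no $T_s$ contains one, the weights equal $1$, and Theorems \ref{real} and \ref{koebe} give $Df^{j'-j}(f^jx)\asymp|J_{j'}|/|J_j|$.

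Suppose that $T_j$ contains a critical point $c$ of order $d$. Then $|T_j|\asymp|J_j|\asymp L_k(c)$. Since $Df(y)\asymp|y-c|^{d-1}$, we get $|J_{j+1}|\asymp|J_j|^d$, and hence $Df(f^jx)\asymp w_k(f^jx)\,|J_{j+1}|/|J_j|$. Multiplying this bounded number of estimates proves the lemma.
\end{proof}

The critical points of $f^{q_k}$ form the set
$$C_k=\{f^{-j}c:\ c\text{ critical},\ 0\le j<q_k\},$$
whose elements we call \textbf{centres}. By (\ref{cover}), $\sum_{z\in C_k}L_{k-1}(z)\le2N$. The \textbf{depth} of $x$ is $\dep_k(x)=\delta(x,C_k)/\theta_k$.

\begin{lemm}\label{depth}
For all $x$ and $R\ge1$,
$$L_k(x)\asymp\frac{L_{k-1}(x)}{(1+\dep_k(x))^2},\qquad |\{\dep_k\ge R\}|\lesssim\frac1R .$$
\end{lemm}
\begin{proof}
For $j\le q_k$ we have $W_{k,j}\asymp W_{k-1,j}$, by (\ref{w}) and Corollary \ref{geo}(c). Comparing Lemma \ref{master} at the levels $k$ and $k-1$ shows that $L_k/L_{k-1}$ takes comparable values at $x$ and $f^jx$. This holds first for $x\notin C_k$, and then for all $x$ by continuity. If $\dep_k(x)\le3$, some $f^jx$ with $j<q_k$ is within $3\theta_k$ of a critical point, and Corollary \ref{geo} gives $L_k(x)\asymp L_{k-1}(x)$.

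Next, $f^{q_k}$ has negative Schwarzian derivative outside $C_k$. We recall the usual argument (cf.\ \cite{dFdM,dFG1}). The Schwarzian $Sf$ is bounded above, $-Sf(y)\gtrsim|y-c|^{-2}$ near a critical point $c$, and
$$Sf^{q_k}(x)=\sum_{j<q_k}Sf(f^jx)\,Df^j(x)^2 .$$
By Lemma \ref{master} at level $k-1$ and (\ref{cover}), the positive terms sum to $O(\max L_{k-1})\,L_{k-1}(x)^{-2}$. Let $j<q_k$ be the first time at which $f^jx$ lies in $B_{k-1}(c)$ for some critical $c$. Then $W_{k-1,j}(x)=1$, so the $j$-th term is negative, of modulus $\gtrsim L_{k-1}(x)^{-2}$. Since $\max L_{k-1}\to0$, the sum is negative.

Now let $\dep_k(x)>3$. The component of $S^1\setminus C_k$ containing $x$ has $\mu$-measure less than $2\theta_{k-1}$. Take in it a maximal string of consecutive $\theta_k$-arcs which passes through $x$ and stays at depth at least $1$. The two extreme arcs contain points of depth at most $3$. Hence their lengths, and that of the whole string, are $\asymp L_{k-1}(x)$. Theorem \ref{yoc} for $F=f^{q_k}$ gives the first assertion.

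The points with nearest centre $z$ and depth in $[\nu,\nu+1]$ therefore have measure $\lesssim L_{k-1}(z)/\nu^2$. Summing over $z$ and $\nu\ge\lfloor R\rfloor$ gives the second assertion.
\end{proof}

For $l\ge0$ let $Z_{k,l}=\bigcup_{z\in C_k}B_{k+l}(z)$.

\begin{lemm}\label{spike}
There are positive numbers $\varepsilon_l\to0$ and $\eta_l$, independent of $k$, such that:
\begin{itemize}
\item[(a)] $|Z_{k,l}|\le\varepsilon_l$, and $L_{k+l}(z)\ge\eta_lL_{k-1}(z)$ for $z\in C_k$;
\item[(b)] $Df^{q_k}\lesssim1$ everywhere, $Df^{q_k}\le\varepsilon_l$ on $Z_{k,l}$, and $Df^{q_k}\ge\eta_l$ outside $Z_{k,l}$;
\item[(c)] if $0\le p\le q_k$, $x\notin Z_{k,l}$ and $\delta(x,y)\le\theta_{k+l+2}$, then $Df^p(y)\asymp Df^p(x)$, with constants independent of $l$;
\item[(d)] if $0\le p\le q_k$ and $\|n\rho\|\le\theta_{k-1}$, then $\int_{S^1}Df^p(f^nx)\,dx\lesssim1$.
\end{itemize}
\end{lemm}
\begin{proof}
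(a) The first bound follows from Corollary \ref{geo}(b) and (\ref{cover}). A point $z\in C_k$ has depth $0$ at all levels $k,\dots,k+l$, so the second follows from Lemma \ref{depth}.

(b) Since $L_k(f^{q_k}x)\asymp L_k(x)$, Lemma \ref{master} gives $Df^{q_k}\asymp W_{k,q_k}$. On $Z_{k,l}$ one factor is at most $(L_{k+l}(c)/L_k(c))^{d(c)-1}$, which tends to $0$ uniformly as $l\to\infty$. Outside $Z_{k,l}$ each of the at most $2N$ non-trivial factors is $\gtrsim_l1$, by Corollary \ref{geo}(c).

(c) Let $j<p$ and let $c$ be critical. Then $\delta(f^jx,c)\ge\theta_{k+l}>2\delta(x,y)$, so $\delta(f^jx,c)$ and $\delta(f^jy,c)$ differ by a factor of at most $2$. Such a factor changes the level by at most $2$. Corollary \ref{geo}(c) and (\ref{w}) thus give $w_k(f^jx)\asymp w_k(f^jy)$, whence $W_{k,p}(x)\asymp W_{k,p}(y)$. Now apply Lemma \ref{master} and Corollary \ref{geo}(a).

(d) Lemma \ref{master} at level $k-1$ and Corollary \ref{geo}(a) give
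$$Df^p(f^nx)\lesssim L_{k-1}(f^px)/L_{k-1}(x).$$
The integral of the right side over an arc $B_{k-1}(x_j)$ is $\asymp L_{k-1}(f^px_j)$. Sum over $q_k$ consecutive points $x_j$ of an orbit and use (\ref{cover}).
\end{proof}

Parts (c) and (d) say that a small displacement has little effect on $Df^p$. The next two lemmas show that a displacement at the scale of $p$ has a large effect.

\begin{lemm}\label{move}
For every $T>0$ there is $\gamma(T)>0$ with the following property. If $\theta_m<(N+1)\|n\rho\|\le\theta_{m-1}$, then for some $i\in\{1,\dots,N\}$
$$|\{x:\ Df^{q_m}(f^{in}x)>T\,Df^{q_m}(x)\}|\ge\gamma(T).$$
\end{lemm}
\begin{proof}
Put $\tau=\|n\rho\|$. Choose $l_0$, depending only on $N$, such that $\theta_{m+l_0}<\tau/4$. Then choose $l>l_0$ with $T\varepsilon_l<\eta_{l_0}$.

Fix a critical point $c$ and let $z=f^{-j}c$, $0\le j<q_m$. The open arcs of $\delta$-radius $\tau/2$ about $z,f^nz,\dots,f^{Nn}z$ are disjoint, and they lie in an open arc of $\mu$-measure at most $\theta_{m-1}$. By (\ref{sep}) this arc contains at most $N$ centres, one of which is $z$. So $\delta(f^{in}z,C_m)\ge\tau/2$ for some $i=i(z)\in\{1,\dots,N\}$.

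For $x\in B_{m+l}(z)$ we then have $x\in Z_{m,l}$ and $f^{in}x\notin Z_{m,l_0}$. Lemma \ref{spike}(b) gives the required inequality at $x$. The arcs $B_{m+l}(z)$ are disjoint, and their total length is at least $\eta_l$ by Lemma \ref{spike}(a) and (\ref{cover}). Hence one value of $i$ works with $\gamma(T)=\eta_l/N$.
\end{proof}

\begin{lemm}\label{tunnel}
There is $\gamma_0>0$ with the following property. Suppose that $f^n$ moves points by the $\delta$-distance $b\theta_m$ in the direction opposite to that of $f^{q_m}$, where $b\ge1$ and $2N(b+2)\theta_m\le\theta_{m-1}$. Put $i=\lfloor b\rfloor$. Then
$$|\{x:\ Df^{iq_m}(f^nx)\ge\gamma_0i^2\}|\ge\gamma_0 .$$
\end{lemm}
\begin{proof}
Call the direction of $f^{q_m}$ forward. Fix a critical point $c$. For $z=f^{-j}c$, $0\le j<q_m$, consider the open arc of $\mu$-measure $\theta_{m-1}$ immediately behind $z$. These arcs are disjoint, and each contains at most $N-1$ centres. So each contains a centre-free arc of $\mu$-measure at least $\theta_{m-1}/N$ whose forward endpoint $v$ is a centre.

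Let $Y_z$ be the set of points behind $v$ at $\delta$-distance between $\theta_m$ and $2\theta_m$. By Lemma \ref{depth}, $|Y_z|\asymp L_{m-1}(z)$. Hence $Y=\bigcup_z Y_z$ has measure $\gtrsim1$.

Let $x\in Y_z$ and $y=f^nx$. The points $f^{tq_m}y$, $0\le t\le i$, lie behind $v$ and have $v$ as a nearest centre. All of them have depth at least $1$, so $W_{m,iq_m}(y)=1$. Moreover $\dep_m(y)\ge i$, $\dep_m(f^{iq_m}y)\le3$ and $iq_m\le q_{m+1}$. Lemmas \ref{master} and \ref{depth} give
$$Df^{iq_m}(y)\asymp L_m(f^{iq_m}y)/L_m(y)\gtrsim i^2. \qedhere$$
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{second}}

We first state the lemmas on which the two proofs rest. They are proved in Section 5. Write $f=f_1$, $g=f_2$, $\alpha=\rho_1$, $\beta=\rho_2$. Unprimed symbols refer to $f$, and primed ones such as $q'_m,\theta'_m$ refer to $g$.

\begin{defi}{\rm
A sequence of integers $(n_k)$ is \textbf{admissible} for $f$ if $\|n_k\alpha\|\to0$ and for every $\varepsilon>0$ there is $\eta>0$ such that $|A|<\eta$ implies $|f^{\pm n_k}A|<\varepsilon$ for all $k$.}
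\end{defi}

Sums of admissible sequences are admissible, and so are their products with bounded integer sequences. In Lemmas \ref{transfer}--\ref{pure}, $\psi$ is a measurable isomorphism between $f$ and $g$.

\begin{lemm}\label{transfer}
The maps $f$ and $g$ have the same admissible sequences. These include $(q_{m(k)})$ and $(q'_{m(k)})$ whenever $m(k)\to\infty$. If $(n_k)$ and $(p_k)$ are admissible, then
\begin{equation}\label{key}
\frac{Dg^{p_k}(g^{n_k}\psi x)}{Df^{p_k}(f^{n_k}x)}\longrightarrow1\quad\text{in measure.}
\end{equation}
\end{lemm}

\begin{lemm}\label{digits}
For every admissible sequence there is $R$ such that each positive term $n$ and each large level $k$ satisfy:
\begin{itemize}
\item[(a)] if $q_k\le n<q_{k+1}$, then $n\le Rq_k$ or $n\ge q_{k+1}/R$;
\item[(b)] if $2N\|n\alpha\|\le\theta_{k-1}$, then $\|n\alpha\|\le R\theta_k$.
\end{itemize}
The same holds with $g$ in place of $f$.
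\end{lemm}

\begin{lemm}\label{level}
There is an integer $C_0$ with the following property. Let $m_-=m_-(k)$ be the least index with $q'_{m_-}>q_{k-C_0}$. Then $\|q_k\beta\|/\theta'_{m_--1}\to0$ along any sequence of levels with $a_{k+1}\to\infty$.
\end{lemm}

\begin{lemm}\label{pure}
Let $k$ run through a sequence with $a_{k+1}\to\infty$. Let $m=m(k)\to\infty$ be such that $\theta'_{m-1}/\theta'_m\to\infty$ and $\|q_k\beta\|/\theta'_m$ stays between two positive constants. Then $q_k/q'_m$ is bounded.
\end{lemm}

For Theorem \ref{second}, let $\psi$ be an orientation preserving topological conjugation with $0<D\psi(x_0)<\infty$. Then $\alpha=\beta$, and $\psi$ preserves the invariant metrics. A \textbf{mark} of level $k$ is a pair $(c,j)$, where $0\le j<q_k$ and $c$ is a critical point of $f$ or of $g$. It has the order $d(c)$, and it is located at $f^{-j}c$ or at $\psi^{-1}g^{-j}c$ respectively.

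Fix $M\ge1$ and let $V_k=\{x:\delta(x,x_0)<M\theta_{k-1}\}$. Only boundedly many marks lie within $(M+1)\theta_{k-1}$ of $x_0$. So any sequence of levels has a subsequence along which these marks split into a fixed number of \textbf{clusters} with the following properties.
\begin{itemize}
\item For each fixed $l$, every cluster has $\delta$-diameter at most $\theta_{k+l}$ when $k$ is large.
\item Different clusters are at least $\theta_{k+l_0}$ apart, for some fixed $l_0\ge0$.
\item The critical points represented in a cluster, and whether the cluster meets $V_k$, do not depend on $k$.
\end{itemize}
By (\ref{sep}) a cluster contains at most one mark of each critical point.

\begin{lemm}\label{cluster}
In a cluster meeting $V_k$, the product $D_1$ of the orders of the marks of $f$ equals the product $D_2$ of the orders of the marks of $g$. An empty product is $1$.
\end{lemm}

\medskip
\noindent\textbf{Proof of Theorem \ref{main}.}
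Put $\tau_k=\|q_k\beta\|$. By Lemma \ref{transfer}, $\tau_k\to0$. We claim that
\begin{equation}\label{goal}
a_{k+1}\tau_k\to0 .
\end{equation}
If not, pass to a subsequence along which $a_{k+1}\tau_k$ is bounded away from zero. Then $a_{k+1}\to\infty$. Let $R$ be a constant for which Lemma \ref{digits} holds both for $(q'_m)$ with respect to $f$ and for $(q_k)$ with respect to $g$.

Let $m_-$ be as in Lemma \ref{level}, and let $m_+$ be the largest index with $q'_{m_+}\le q_k$. By Lemma \ref{level} and (\ref{sep}),
$$\theta'_{m_--1}/\tau_k\to\infty,\qquad \theta'_{m_+}/\tau_k\le1 .$$
By Lemma \ref{digits}(a), each $q'_m$ with $m_-\le m\le m_+$ is within a factor $R$ of one of the numbers $q_{k-C_0},\dots,q_{k+1}$. Since $q'_{m+2}\ge2q'_m$, the difference $m_+-m_-$ is bounded. Along a further subsequence we can therefore choose $m\in[m_-,m_+]$ such that $\theta'_{m-1}/\tau_k\to\infty$ while $\theta'_m/\tau_k$ is bounded. Lemma \ref{digits}(b) for $g$ gives $\tau_k\le R\theta'_m$.

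The hypotheses of Lemma \ref{pure} now hold, so $q_k/q'_m$ is bounded. Also $q'_{m+1}/q'_m\to\infty$, because $\theta'_{m-1}/\theta'_m\to\infty$. Hence $q'_{m+1}>Rq_k$ for large $k$, and Lemma \ref{digits}(a) forces $q'_{m+1}\ge q_{k+1}/R$. Consequently
$$a_{k+1}\tau_k\le\frac{R\,a_{k+1}}{q'_{m+1}}\le\frac{R^2a_{k+1}}{q_{k+1}}\le\frac{R^2}{q_k}\to0 .$$
This contradiction proves (\ref{goal}).

The next step is classical (cf.\ \cite{KL}). Let $P_k$ be the integer nearest to $q_k\beta$. The integer $P_{k+1}-a_{k+1}P_k-P_{k-1}$ has modulus at most $\tau_{k+1}+a_{k+1}\tau_k+\tau_{k-1}$, so it vanishes for large $k$. Thus $P_k$ eventually satisfies the same recursion as the numerators and denominators of the convergents $p_k/q_k$ of $\alpha$. Since $p_kq_{k-1}-p_{k-1}q_k=\pm1$, there are integers $A,B$ with $P_k=Aq_k+Bp_k$ for all large $k$. Dividing by $q_k$ gives $\beta=A+B\alpha$. The same argument for $\psi^{-1}$ gives $\alpha=A'+B'\beta$ with integers $A',B'$. As $\alpha$ is irrational, $BB'=1$, so $B=\pm1$.

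Let $\varphi_1,\varphi_2$ linearize $f,g$. The function $\varphi_2\circ\psi-B\varphi_1$, with values in $S^1$, is $f$-invariant. By Theorem \ref{erg} it equals a constant $t$ almost everywhere. So $\psi$ agrees almost everywhere with the conjugating homeomorphism $\varphi_2^{-1}\circ(B\varphi_1+t)$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{second}.}
(1) Give a mark of order $d$ the weight $\log d$ if it belongs to $f$, and $-\log d$ if it belongs to $g$. By Lemma \ref{cluster}, each cluster contained in $V_k$ has total weight zero. For large $k$ at most two clusters meet both $V_k$ and its complement. So the total weight of the marks in $V_k$ is bounded by a constant independent of $M$.

On the other hand, the number of marks of a given critical point in $V_k$ differs from $2Mq_k\theta_{k-1}$ by at most $2$, and $2q_k\theta_{k-1}>1$. Hence $M\,|\log\mathcal D(f)-\log\mathcal D(g)|$ is bounded independently of $M$. This proves (1).

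(2) Take $M=1$. Let $c$ be a critical point of $f$ and $c'$ the critical point of $g$. For each $k$ some mark of $c$ lies in $V_k$. For all large $k$ there is a mark of $c'$ within $\theta_{k+3}$ of it, since otherwise a subsequence would give a cluster with $D_2=1<D_1$. Thus there are integers $s_k$ with $|s_k|<q_k$ and
$$\delta'(\psi(c),g^{s_k}c')\le\theta_{k+3}.$$
Then $\|(s_{k+1}-s_k)\alpha\|\le2\theta_{k+3}<\theta_{k+1}$ and $|s_{k+1}-s_k|<q_{k+2}$. By (\ref{sep}) the sequence $s_k$ is eventually equal to a constant $s$, and so $\psi(c)=g^sc'$.

The last assertion follows because a monotone function has a finite derivative almost everywhere. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{class}.}
By Theorem \ref{main} a measurable isomorphism $\psi$ may be taken to be a homeomorphism. After conjugating $f_2$ by $x\mapsto-x$ if necessary, it preserves orientation. It sends Lebesgue measure to an equivalent measure, so it is absolutely continuous and has a finite positive derivative at some point. Theorem \ref{second} gives the equality of the total orders.

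In the case of one critical point it also gives $\psi(c_1)=f_2^s(c_2)$ for some $s$, which is (1). If $f_1=f_2$, then $h$ is the identity, which is (2). Part (3) follows from these statements and Theorem \ref{rig}. \qed

\section{Proofs of Lemmas \ref{transfer}--\ref{cluster}}

We shall use repeatedly that a measurable isomorphism and its inverse send sets of small measure to sets of uniformly small measure.

\begin{proof}[Proof of Lemma \ref{transfer}]
By Lemma \ref{spike}(a),(b), every measurable set $A$ satisfies
$$|f^{q_k}A|\lesssim|A|,\qquad |f^{-q_k}A|\le\varepsilon_l+|A|/\eta_l\quad\text{for all }l.$$
So $(q_{m(k)})$ is admissible for $f$. Likewise $(q'_{m(k)})$ is admissible for $g$.

Let $(n_k)$ be admissible for $f$ and let $u$ be a measurable function. Then
\begin{equation}\label{lusin}
u\circ f^{n_k}\to u\quad\text{in measure.}
\end{equation}
Indeed, $f^{n_k}$ tends uniformly to the identity. By Lusin's theorem $u$ is uniformly continuous on a compact set $E$ of almost full measure. By admissibility, $E\cap f^{-n_k}E$ has almost full measure, uniformly in $k$.

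The function $u=\exp(2\pi i\,\varphi_2\circ\psi)$ satisfies $u\circ f^n=e^{2\pi in\beta}u$, so (\ref{lusin}) gives $\|n_k\beta\|\to0$. The second condition of admissibility passes to $g$, because $g^n=\psi f^n\psi^{-1}$. Hence $(n_k)$ is admissible for $g$. The converse is symmetric.

Finally, let $J$ be the Jacobian of $\psi$, so that $|\psi A|=\int_AJ$ and $0<J<\infty$ almost everywhere. Computing $|g^p\psi A|=|\psi f^pA|$ in two ways gives
$$Dg^p(\psi x)\,J(x)=J(f^px)\,Df^p(x)\quad\text{a.e.}$$
So the quotient in (\ref{key}) equals $J(f^{n_k+p_k}x)/J(f^{n_k}x)$. By (\ref{lusin}) both terms tend to $J(x)$ in measure.
\end{proof}

\begin{proof}[Proof of Lemma \ref{digits}]
By Lemma \ref{depth} and admissibility there is $R_0$, independent of $n$ and $k$, such that
$$|f^{-tn}\{\dep_k\ge R_0\}|<\frac1{N+1}\qquad(0\le t\le N).$$
So for some $x$ all the points $f^{tn}x$, $0\le t\le N$, have depth less than $R_0$. Two of them have nearest centres coming from the same critical point. Hence there are $t\in\{1,\dots,N\}$ and $|s|<q_k$ with
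\begin{equation}\label{near}
\|(tn-s)\alpha\|\le2R_0\theta_k .
\end{equation}
Put $R=N+1+2R_0$.

(a) Suppose that $q_k\le n<q_{k+1}/R$. Let $r=tn-s$, and let $P$ be the integer nearest to $r\alpha$. With $p_k/q_k$ the $k$-th convergent of $\alpha$,
$$|q_kP-p_kr|\le|r|\theta_k+q_k\|r\alpha\|\le Rn\theta_k<1 .$$
So $(r,P)=b\,(q_k,p_k)$ for an integer $b$. By (\ref{near}), $|b|\le2R_0$. Therefore $n\le tn\le(2R_0+1)q_k\le Rq_k$.

(b) Here $\|tn\alpha\|=t\|n\alpha\|\le\theta_{k-1}/2$. If $s=0$, the claim follows at once from (\ref{near}). If $s\ne0$, then (\ref{sep}) and (\ref{near}) give $\theta_{k-1}\le2R_0\theta_k+\theta_{k-1}/2$, and again $\|n\alpha\|\le\theta_{k-1}/2\le2R_0\theta_k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{level}]
Let $K$ be the constant of Lemma \ref{spike}(c) for $f$, and let $\gamma=\gamma(2K)$ be given by Lemma \ref{move} for $g$. Choose $l$ so large that $|A|\le2\varepsilon_l$ implies $|\psi A|<\gamma$. Put $C_0=l+3$.

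Fix $j\ge1$ and let $n=jq_k$. For large $k$ we have $\|n\beta\|=j\|q_k\beta\|$. Define $m$ by
$$\theta'_m<(N+1)\|n\beta\|\le\theta'_{m-1}.$$
Then $m\to\infty$. Put $p=q'_m$, and let $i\le N$ be given by Lemma \ref{move} for $g$. As sequences in $k$, both $p$ and $in$ are admissible.

Suppose that $p\le q_{k-C_0}$ for infinitely many $k$. Since $a_{k+1}\to\infty$, we have $\|in\alpha\|\le Nj\theta_k\le\theta_{k-1}$ for large $k$. Lemma \ref{spike}(c) at level $k-C_0$ gives
$$Df^p(f^{in}x)\le K\,Df^p(x)$$
outside $Z_{k-C_0,l}$, a set of measure at most $\varepsilon_l$. By (\ref{key}), for large such $k$,
$$Dg^p(g^{in}\psi x)\le2K\,Dg^p(\psi x)$$
outside a set $A$ with $|A|\le2\varepsilon_l$. Since $|\psi A|<\gamma$, this contradicts Lemma \ref{move}.

Hence $m\ge m_-$ for all large $k$, and so $(N+1)j\|q_k\beta\|\le\theta'_{m_--1}$. The constant $C_0$ does not depend on $j$, and $j$ is arbitrary. This proves the lemma.
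\end{proof}

\begin{proof}[Proof of Lemma \ref{pure}]
Let $R^{-1}\le\|q_k\beta\|/\theta'_m\le R$, and fix an integer $j\ge R$. Put $n=\pm jq_k$, with the sign chosen so that $g^n$ and $g^{q'_m}$ move points in opposite directions. Put
$$b=j\|q_k\beta\|/\theta'_m\in[j/R,\,jR],\qquad i=\lfloor b\rfloor,\qquad p=iq'_m .$$
As sequences in $k$, both $n$ and $p$ are admissible.

For large $k$, Lemma \ref{tunnel} applies to $g$. It gives a set $Y$ with $|Y|\ge\gamma_0$ on which $Dg^p\circ g^n\ge\gamma_0i^2$. We have $|\psi^{-1}Y|\ge\gamma_1$, where $\gamma_1>0$ depends only on $\gamma_0$ and $\psi$. By (\ref{key}), for large $k$ the inequality $Df^p\circ f^n\ge\gamma_0i^2/2$ holds on a set of measure at least $\gamma_1/2$. Therefore
$$\int_{S^1}Df^p(f^nx)\,dx\ge\tfrac14\gamma_0\gamma_1\,(j/R-1)^2 .$$
Also $\|n\alpha\|\le j\theta_k\le\theta_{k-1}$ for large $k$. If $p\le q_k$, Lemma \ref{spike}(d) bounds the integral by a constant independent of $j$. So for a sufficiently large fixed $j$ we must have $q_k<p\le jRq'_m$ for all large $k$.
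\end{proof}

\begin{proof}[Proof of Lemma \ref{cluster}]
By the symmetry between $\psi$ and $\psi^{-1}$ we may assume that the cluster contains a mark of $f$, located at $z\in C_k$. Every mark outside the cluster is at $\delta$-distance at least $\theta_{k+l_0}$ from $z$. Fix $l\ge l_0+2$ and put
$$\sigma(y)=\frac{L_{k+l}(y)}{L_k(y)},\qquad \sigma'(y)=\frac{|\psi B_{k+l}(y)|}{|\psi B_k(y)|},\qquad z^*=f^{q_k}z .$$
The function $\sigma'\circ\psi^{-1}$ plays for $g$ the role that $\sigma$ plays for $f$. We first show that, for large $k$,
\begin{equation}\label{power}
\sigma(z^*)\asymp\sigma(z)^{D_1},\qquad \sigma'(z^*)\asymp\sigma'(z)^{D_2},
\end{equation}
with constants that may depend on $l_0$ but not on $l$.

Let $(c,j)$ be a mark of $f$ in the cluster, of order $d$. For large $k$ both $B_k(f^jz)$ and $B_{k+l}(f^jz)$ contain $c$. So $f$ raises their lengths to the power $d$, up to bounded factors, and $\sigma(f^{j+1}z)\asymp\sigma(f^jz)^d$.

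At every other time $j<q_k$, the arc $B_{k+l}(f^jz)$ is at $\delta$-distance at least $\theta_{k+l_0+2}$ from all critical points. Hence $w_k\gtrsim_{l_0}1$ on it. Consider a run $j\le s<j'$ of such times. Lemma \ref{master} gives
$$Df^{j'-j}\asymp L_k(f^{j'}z)/L_k(f^jz)\quad\text{on }B_{k+l}(f^jz),$$
and integration yields $\sigma(f^{j'}z)\asymp\sigma(f^jz)$. There are at most $N$ marks of $f$ in the cluster and at most $N+1$ runs, so the first relation in (\ref{power}) follows. The same argument along the $g$-orbit of $\psi(z)$ gives the second.

Now consider the four arcs $B_k(z)$, $B_{k+l}(z)$, $B_k(z^*)$, $B_{k+l}(z^*)$. By Corollary \ref{geo}(a) they lie within distance $\lesssim_ML_{k-1}(x_0)$ of $x_0$. By Lemma \ref{spike}(a) and (\ref{power}) their lengths are $\gtrsim_{M,l}L_{k-1}(x_0)$. Since $\psi$ is differentiable at $x_0$, each of these arcs $A$ satisfies $|\psi A|/|A|\to D\psi(x_0)>0$ as $k\to\infty$. Hence
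$$\sigma'(z)/\sigma(z)\to1,\qquad \sigma'(z^*)/\sigma(z^*)\to1 .$$
With (\ref{power}) this gives $\sigma(z)^{D_1}\asymp\sigma(z)^{D_2}$ for large $k$, with constants independent of $l$. But $\sigma(z)\lesssim\lambda^l$ by Corollary \ref{geo}(b), and $l$ can be taken arbitrarily large. Therefore $D_1=D_2$.
\end{proof}

\end{document}
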